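\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Hc}{\mathbf{H}_{\mathbf{C}}}
\newcommand{\PU}{\mathbf{PU}}
\newcommand{\DimT}{\underline{\dim}^{\mathrm{T}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{The spherical Hausdorff dimension of limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
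\maketitle

\begin{abstract}
We prove that the conical limit set of any Zariski-dense discrete subgroup $\Gamma$ of $\PU(1,n)$ has Hausdorff dimension $\min\{\delta_\Gamma,\,n-1+\delta_\Gamma/2\}$ for the spherical metric, where $\delta_\Gamma$ is the growth exponent. This formula was proposed by Dufloux. More generally, we compute this dimension for every non-elementary discrete group of isometries of a rank one symmetric space.

When the Bowen-Margulis-Sullivan measure is finite, we also find the dimension of the Patterson-Sullivan measure along chains, and we show that the transverse measure is absolutely continuous if $\delta_\Gamma>2n-2$.

The proofs rest on a Marstrand-type theorem for projections along chains, in which the centre of projection is restricted to a fractal set.
\end{abstract}

\section{Introduction}

The boundary of the complex hyperbolic space $\Hc^n$, $n\ge2$, carries two natural kinds of metrics. The group $\PU(1,n)$ acts conformally for the Gromov metrics. For these, the conical limit set $\Lambda_\Gamma^c$ of a non-elementary discrete subgroup $\Gamma$ has Hausdorff dimension $\delta_\Gamma$ \cite{BJ,Paulin}. The boundary is also the unit sphere of $\mathbf C^n$, and the action is not conformal for the spherical metric. If $\dim_E$ denotes the Hausdorff dimension for this metric, the comparison theorem of \cite{BTW} gives
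\[ \max\Big\{\frac{\delta_\Gamma}{2},\,\delta_\Gamma-1\Big\}\le\dim_E(\Lambda_\Gamma^c)\le\min\Big\{\delta_\Gamma,\,n-1+\frac{\delta_\Gamma}{2}\Big\}. \]

Dufloux \cite{D1} asked for the exact value. Assuming that $\Gamma$ is Zariski-dense and that its Bowen-Margulis-Sullivan (BMS) measure $\lambda$ is finite, he proved
\[ \dim_E(\Lambda_\Gamma^c)\ge\delta_\Gamma-\tfrac12\dim(\lambda,Z), \]
where $\dim(\lambda,Z)$ is the dimension of $\lambda$ along the centre of the Heisenberg group. He showed that $\dim(\lambda,Z)=0$ for Schottky groups in good position, a case later placed in the theory of hyperconvex representations \cite{PSW}. The general value of $\dim(\lambda,Z)$ was left open in \cite{D1,D2}. In \cite[\S7.3]{D1} it is asked whether, under the same two hypotheses, the upper bound above is always attained.

We answer these questions, and the formula for the limit set requires neither hypothesis. Let $X$ be a hyperbolic space over the reals, the complex numbers, the quaternions or the octonions, with curvature equal to $-1$ in the first case and ranging over $[-4,-1]$ in the others. For a complete totally geodesic submanifold $Y$, let $p(Y)$ be the multiplicity of the curvature $-1$ along a geodesic of $Y$. Thus $p(\mathbf H^k_{\mathbf F})=(k-1)\dim_\R\mathbf F$.

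\begin{theoremA}[theorem \ref{th.sets}]
Let $\Gamma$ be a non-elementary discrete group of isometries of $X$, and let $Y$ be the smallest complete totally geodesic submanifold whose boundary contains the limit set. Then
\[ \dim_E(\Lambda_\Gamma^c)=\min\Big\{\delta_\Gamma,\ \frac{\delta_\Gamma+p(Y)}{2}\Big\}. \]
In particular, $\dim_E(\Lambda_\Gamma^c)=\min\{\delta_\Gamma,\,n-1+\delta_\Gamma/2\}$ for every Zariski-dense discrete subgroup of $\PU(1,n)$.
\end{theoremA}

If $\Gamma$ is geometrically finite, the non-conical limit points are countable, so the formula holds for the whole limit set $\Lambda_\Gamma$.

Suppose now that $X$ is not real hyperbolic. Let $G=KAN$ be its connected isometry group, $Z$ the centre of $N$, and $p=p(X)$. Sending a point $\xi\in\partial X$ to infinity identifies $\partial X\setminus\{\xi\}$ with $N$. Dividing by $Z$ then gives a map $\pi_\xi:\partial X\setminus\{\xi\}\to N/Z\simeq\R^p$, whose fibres are the chains through $\xi$.

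\begin{theoremB}[theorem \ref{th.bms}]
Let $\Gamma\subset G$ be discrete and Zariski-dense, with finite BMS measure $\lambda$ and Patterson-Sullivan measure $\mu$. The dimensions of $\lambda$ along $Z$ and transverse to $Z$ are
\[ \dim(\lambda,Z)=\max\{0,\delta_\Gamma-p\},\qquad\DimT(\lambda,N/Z)=\min\{\delta_\Gamma,p\}. \]
For the spherical metric, $\mu$ is exact-dimensional of dimension $\min\{\delta_\Gamma,(\delta_\Gamma+p)/2\}$. If $\delta_\Gamma>p$, then $\pi_\xi\mu$ is absolutely continuous for $\mu$-almost every $\xi$.
\end{theoremB}

Both theorems come from a projection theorem which holds for arbitrary sets and measures (theorem \ref{th.proj}). Here is a special case.

\begin{theoremC}[theorem \ref{th.bms}]
Let $\Gamma$ and $\mu$ be as in theorem B, and let $\mathcal E$ be any Borel subset of $\partial X$. For $\mu$-almost every $\xi$, the set $\pi_\xi(\mathcal E\setminus\{\xi\})$ has dimension $\min\{\dim_E\mathcal E,p\}$, and it has positive Lebesgue measure if $\dim_E\mathcal E>p$.
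\end{theoremC}

The regime $\delta_\Gamma>p$ is not confined to lattices. For $n=2,3$, Dey and Liu \cite{DL} found subgroups of $\PU(1,n)$ with exponent less than, but arbitrarily close to, that of a lattice. A simple combination argument gives convex cocompact examples.

\begin{theoremD}[proposition \ref{prop.examples}]
For each $n\ge2$ there is a Zariski-dense convex cocompact subgroup of $\PU(1,n)$ which is not a lattice and has $\delta_\Gamma>2n-2$. For $n=2$ it can be taken to be a Schottky group.
\end{theoremD}

Combining a Ledrappier-Young formula with a projection theorem is a familiar scheme for self-affine sets. It was carried out in the plane by B\'ar\'any, Hochman and Rapaport \cite{BHR}, for limit sets in $\mathbf P(\R^3)$ by Li, Pan and Xu \cite{LPX}, and for affine systems in $\R^d$ with simple Lyapunov spectrum by Li, Pan and Zhang \cite{LPZ}, who build on work of Wu \cite{Wu}. In our situation the maps are not affine and the spectrum is not simple.

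The closest relatives of theorem \ref{th.proj} are due to Orponen and Shmerkin \cite{OS} and to Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. The latter prove Marstrand's dimension formula for linear projections of any Borel set, in directions typical for a measure that is non-concentrated at every scale. We need a non-linear family of projections and a hypothesis bearing only on most scales, and we also obtain absolute continuity. Our proof does not use these results.

Here is the strategy. The Ledrappier-Young formula of \cite{D1} splits the Gromov dimension of a measure as $d_Z+d_T$, along and transverse to the chains, and the spherical dimension is at least $d_T+d_Z/2$. The projection theorem then forces $d_T\ge\min\{d_T+d_Z/2,\,p\}$, so $d_Z=0$ or $d_T=p$. To prove the projection theorem we bound the Littlewood-Paley pieces of $\pi_\xi\mu$ in $L^r$. A small motion of $\xi$ changes the relative phases of distant parts of a chain. This produces only a slight cancellation, but when $r$ is close enough to $1$ a slight cancellation outweighs the whole loss in H\"older's inequality. The induction on scales is modelled on decoupling \cite{BD}, and the cancellation at each scale on Dolgopyat's method as used in \cite{DJ}. Exponents close to $1$ also appear in the work \cite{ARW} on absolute continuity of projections.

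Section 2 collects the geometry and section 3 proves the projection theorem. Section 4 applies it to invariant measures with a product structure. Section 5 contains the applications to limit sets and a discussion.

We write $f\mu$ for the image of a measure $\mu$ by a map $f$. The notation $\dim_*\mu\ge s$ means that the lower pointwise dimension of $\mu$ is at least $s$ almost everywhere; equivalently, $\mu$ vanishes on sets of Hausdorff dimension $<s$. The exponent conjugate to $r$ is $r'$. We put $\Theta_p(t)=\min\{t,(t+p)/2\}$.

\section{Hyperbolic spaces and their boundaries}

\subsection{Basic facts}
Until section \ref{s.formula}, $X$ does not have constant curvature. Let $o$ be the point fixed by $K$, let $M$ be the centralizer of $A$ in $K$, and let $\bar N$ be the group opposite to $N$. The Lie algebra of $N$ is the sum $V\oplus Z$ of two root spaces, with $\dim V=p$; that of $\bar N$ is $\bar V\oplus\bar Z$. We choose $M$-invariant Euclidean norms on $V$ and $Z$, identify $N$ with $V\times Z$ by the exponential map, and write $\pr:N\to V$ for the projection. Let $D=\dim N$. We parametrize $A=\{a_t\}$ so that
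\[ a_{-t}(v,z)a_t=(e^tv,e^{2t}z)=:e^t\cdot(v,z). \]

Let $\infty$ and $0$ be the boundary points with stabilizers $MAN$ and $MA\bar N$. For $g\in G$ put $g^-=g\infty$ and $g^+=g0$. This identifies $G/MA$ with the space $\partial^2X$ of pairs of distinct boundary points. The chart
\[ \phi_g:N\to\partial X\setminus\{g^-\},\qquad n\mapsto(gn)^+, \]
is an isomorphism of real algebraic varieties. The tangent space at $0$ is $\mathfrak g/(\mathfrak m+\mathfrak a+\bar{\mathfrak n})=V\oplus Z$. The stabilizer of $0$ acts on it through the adjoint representation and preserves $V$. Hence $V$ defines a $G$-invariant distribution, called \emph{horizontal}.

\subsection{Metrics on the boundary}
Let $d_E$ be the angle seen from $o$, and let $d_G(\xi,\eta)=e^{-(\xi|\eta)_o}$ be the Gromov metric. Both are $K$-invariant. We denote by $B(\xi,\rho)$ the closed Gromov ball. The \emph{Heisenberg metric} is the left-invariant Carnot-Carath\'eodory metric on $N$; the distance from $e$ to $(v,z)$ is comparable to $\|(v,z)\|=|v|+|z|^{1/2}$. Each $\phi_g$ is locally bilipschitz from the Heisenberg metric to $d_G$, and from the Euclidean metric to $d_E$ (see \cite{Pansu,Bourdon}).

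It follows that a Gromov ball of radius $\rho$ has spherical diameter $O(\rho)$ and is covered by $O(\rho^{-p})$ spherical balls of radius $\rho^2$. So for any $\mathcal E\subset\partial X$,
\begin{equation}\label{eq.upper}
\dim_E\mathcal E\le\Theta_p(\dim_G\mathcal E),
\end{equation}
and the same holds for packing dimensions.

For $\xi\in\partial X$ choose $g\in K$ with $g^+=\xi$, and let $v_\xi=\pr\circ\phi_g^{-1}$. This map is well defined up to an isometry of $V$. If $\vartheta$ is a $C^2$ function near $\xi$, its \emph{horizontal gradient} $\nabla\vartheta(\xi)$ is the gradient at $0$ of $v\mapsto\vartheta(\phi_g(v,0))$. Taylor's formula gives
\begin{equation}\label{eq.taylor}
\vartheta(\xi')=\vartheta(\xi)+\langle\nabla\vartheta(\xi),v_\xi(\xi')\rangle+O\big(\|\vartheta\|_{C^2}\,d_G(\xi,\xi')^2\big).
\end{equation}

\subsection{Projections along chains}
For $\xi\in\partial X$ choose $g$ with $g^-=\xi$, and let $\pi_\xi=\pr\circ\phi_g^{-1}$. Another choice of $g$ composes $\pi_\xi$ with a similarity of $V$. Locally, we make the choice depend smoothly on $\xi$.

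\begin{lemma}\label{lemma.transv}
Every point of $\partial^2X$ has a relatively compact neighbourhood $U\times U'$ in $\partial^2X$, with $U$ open and $U'$ identified with $[0,1)^D$ by a smooth chart, on which the following holds. There is $c_0>0$ such that for $\xi\in U$, $\eta,\eta'\in U'$ and $\zeta\in V$ with $\frac12\le|\zeta|\le2$,
\[ |\pi_\xi\eta-\pi_\xi\eta'|+\big|\nabla_\xi\langle\zeta,\pi_\xi\eta-\pi_\xi\eta'\rangle\big|\ge c_0|\eta-\eta'|. \]
\end{lemma}

\begin{proof}
Let $(\xi_*,\eta_*)$ be the given point. By compactness and continuity it suffices to prove that, for every non-zero $z\in\ker d\pi_{\xi_*}(\eta_*)$, the derivative of $\xi\mapsto d\pi_\xi(\eta_*)z$ maps the horizontal space at $\xi_*$ onto $V$. As this function vanishes at $\xi_*$, the assertion does not depend on the smooth choice of the $\pi_\xi$.

We may assume that $(\xi_*,\eta_*)=(\infty,0)$, so that $z\in Z$, and choose $g=\bar n$ for $\xi=\bar n\infty$. The horizontal vectors at $\infty$ are the tangents to the curves $\xi_t=\exp(tu)\infty$, $u\in\bar V$. We have
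\[ d\pi_{\xi_t}(0)z=\text{the $V$-component of }\operatorname{Ad}(\exp(-tu))z=-t[u,z]. \]
Now $z$ is the raising element of an $\mathfrak{sl}_2$-triple for which $\bar V$ and $V$ are the spaces of weights $-1$ and $1$. So $u\mapsto[u,z]$ is a bijection from $\bar V$ onto $V$.
\end{proof}

\section{A projection theorem}

\subsection{Statement}
The following condition says that, at most scales, a measure does not concentrate near a vertical hyperplane.

\begin{definition}\label{def.diffuse}
A finite measure $\kappa$ on $\partial X$ is \emph{diffuse} if for $\kappa$-almost every $\xi$ and all $\tau,\eps\in(0,1)$ there is $c>0$ such that
\[ \inf_{|w|=1,\ t\in\R}\ \int_{B(\xi,\tau2^{-l})}\big(\langle w,v_\xi\rangle-t\big)^2\,d\kappa\ \ge\ c\,4^{-l}\kappa\big(B(\xi,2^{-l})\big) \]
for all positive integers $l$ outside a set of upper density at most $\eps$.
\end{definition}

\begin{theorem}\label{th.proj}
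Let $\kappa$ be diffuse, and let $\mu$ be a finite measure on $\partial X$ with $\dim_*\mu\ge s>0$ for the spherical metric. For $\kappa$-almost every $\xi$, we have $\dim_*\pi_\xi\mu\ge\min\{s,p\}$, and $\pi_\xi\mu$ is absolutely continuous if $s>p$.
\end{theorem}

\subsection{Two technical lemmata}
We will use the law of large numbers in the following form. Let $(\PP_l)$ be nested partitions of a probability space, let $a\geq1$ be fixed, and let $f_l$ be uniformly bounded functions such that $f_l$ is $\PP_{l+a}$-measurable. Then, almost surely,
\begin{equation}\label{eq.lln}
\sum_{l\le m}\big(f_l-\mathbf E(f_l\,|\,\PP_l)\big)=o(m),
\end{equation}
and this remains true when $l$ is restricted to a residue class. Indeed, in each class modulo $a$ the terms are bounded martingale differences.

Fix a diffuse measure $\kappa$. A set $P$ of positive measure is \emph{$c$-spread at level $l$} if there is $\xi\in P$ such that, for every unit vector $w$, the variance of $\langle w,v_\xi\rangle$ for the normalized restriction $\kappa_P$ is at least $c4^{-l}$.

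\begin{lemma}\label{lemma.cells}
There are nested countable Borel partitions $\PP_l$ of a $\kappa$-conull set, into cells of Gromov diameter at most $2^{-l}$, with the following property. For $\kappa$-almost every $\xi$ and every $\eps>0$ there is $c>0$ such that the cell $P_l(\xi)$ containing $\xi$ is $c$-spread at level $l$, for all $l$ outside a set of upper density at most $\eps$.
\end{lemma}

\begin{proof}
Let $\mathrm{vol}$ be the $K$-invariant probability measure, which is doubling for $d_G$. After reindexing, Christ's cubes \cite[Theorem 11]{Christ} give nested partitions $\PP_l$ of a $\mathrm{vol}$-conull set, with diameters at most $2^{-l}$, and constants $C,\theta>0$ such that
\[ \mathrm{vol}\{\xi\in P:\ d_G(\xi,\partial X\setminus P)\le\tau2^{-l}\}\le C\tau^\theta\,\mathrm{vol}(P)\qquad(P\in\PP_l,\ \tau>0). \]
Let $f_l$ be the indicator of the union of those cells of $\PP_{l+a}$ which contain a point $\xi$ with $B(\xi,2^{-l-a})\not\subset P_l(\xi)$. Then $\mathbf E(f_l|\PP_l)\le C2^{\theta(1-a)}$. By \eqref{eq.lln}, for $\mathrm{vol}$-almost every $\xi$ and every $a$, we have
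\[ B(\xi,2^{-l-a})\subset P_l(\xi)\subset B(\xi,2^{-l}) \]
for all $l$ outside a set of upper density at most $C2^{\theta(1-a)}$. By Fubini's theorem, the same is true for $\kappa$-almost every $\xi$ once the partitions have been moved by a suitable element of $K$. Now apply definition \ref{def.diffuse} with $\tau=2^{-a}$ and $a$ large.
\end{proof}

\begin{lemma}\label{lemma.phases}
Let $(u_i)_{i\in I}$ be finitely many random variables of modulus $1$, let $0<\beta<1$ and $H\ge1$. Assume that for each $i$ we have $|\mathbf E\,u_i\bar u_j|\le1-\beta$ for all $j$ outside a set $I_i$ of at most $H$ indices. If $1<r\le2$ and $r'\ge2\beta^{-1}\log\#I$, then for all complex numbers $x_i$,
\[ \Big(\mathbf E\Big|\sum_ix_iu_i\Big|^r\Big)^{1/r}\le(2H)^{1/r'}\Big(\sum_i|x_i|^r\Big)^{1/r}. \]
\end{lemma}

\begin{proof}
Assume that $\sum|x_i|=1$ and let $t=\min_i\sum_{j\notin I_i}|x_j|$. Expanding the square gives $\mathbf E|\sum x_iu_i|^2\le1-\beta t$, so the left side is at most $e^{-\beta t/2}$. Splitting $I$ along a set $I_i$ which realizes the minimum, we see that the entropy $h=-\sum|x_i|\log|x_i|$ is at most $\log(2H)+t\log\#I$. By Jensen's inequality,
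\[ \Big(\sum|x_i|^r\Big)^{1/r}\ge e^{-h/r'}\ge(2H)^{-1/r'}e^{-\beta t/2}.\qedhere \]
\end{proof}

\subsection{The main estimate}
Fix $U\times U'$ as in lemma \ref{lemma.transv} and a cell $U_0\subset U$. Let $\mu$ be a measure on $U'=[0,1)^D$ giving mass $O(\rho^s)$ to cubes of side $\rho$, where $0<s\le D$. The letters $C,C_0,C_1$ denote constants which depend only on the family $(\pi_\xi)$ on $U\times U'$ and on $c_0$. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on all the fixed data, but not on the frequency $2^m$ below.

Let $\eps<1/4$ be the inverse of an integer and let $c>0$. Denote by $\Omega(\eps,c)$ the set of $\xi\in U_0$ such that $P_l(\xi)$ is $c$-spread at level $l$ for all $l$ outside a set of upper density at most $\eps^2$.

\begin{proposition}\label{prop.main}
Given $\eps$ and $c$, there are an integer $k$ and an exponent $r\in(1,2)$ with the following property. Let $\psi$ be a Schwartz function on $V$ whose Fourier transform is supported in a ball of radius $2^{-k}$ and centre $\zeta$, where $\frac12\le|\zeta|\le2$. Put $\psi_m(y)=2^{mp}\psi(2^my)$. For $\kappa$-almost every $\xi\in\Omega(\eps,c)$ and all large $m$,
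\[ \|\psi_m*\pi_\xi\mu\|_r\le2^{m(p-s+C\eps)/r'}. \]
\end{proposition}

\begin{proof}
\emph{1. Notation.} Let $k$ be a multiple of $1/\eps$, large in terms of $\eps$, $c$ and the constants $C$. Set
\[ a=\eps k,\quad L=2^k,\quad T=16^a,\quad\beta=8^{-a},\quad r'=2Dk/\beta,\quad H=(3T)^D. \]
Note that $L^{D/r'}\le2$ and that $r'/T\to0$ as $k\to\infty$. Let $m$ be large, $R=2^m$ and $J=\lfloor(1-\eps)m/k\rfloor$. For $0\le j<J$ put $l_j=m+4a-k(j+1)$, so that
\[ 2^{-l_j}=\frac{L^{j+1}}{TR},\qquad\eps m\le l_j\le m,\qquad L^{-j-1}\ge R^{\eps-1}. \]

Let $\DD_j$ be the partition of $U'$ into cubes of side $L^{-j}$, and let $\eta_Q$ be the centre of the cube $Q$. For $Q\in\DD_j$ define
\[ F_Q^\xi=\psi_m*\pi_\xi(\mu|_Q),\qquad\GG_i(Q,\xi)=\Big(\sum_{Q'\in\DD_{j+i},\ Q'\subset Q}\|F_{Q'}^\xi\|_r^r\Big)^{1/r}. \]
By H\"older's inequality,
\begin{equation}\label{eq.holder}
\sum_{Q'\in\DD_{j+i},\ Q'\subset Q}\|F_{Q'}^\xi\|_r\le L^{Di/r'}\GG_i(Q,\xi)\le2^i\GG_i(Q,\xi).
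\end{equation}
If $F\in L^r$ has its spectrum in the ball of radius $R/L$ about $R\zeta$, Bernstein's inequality, applied to $F$ and to $e^{-iR\langle\zeta,\cdot\rangle}F$, gives
\begin{equation}\label{eq.bernstein}
\|\partial^\alpha F\|_r\le(3R)^{|\alpha|}\|F\|_r,\qquad\|F(\cdot-b)-e^{-iR\langle\zeta,b\rangle}F\|_r\le\frac{R|b|}{L}\|F\|_r.
\end{equation}

\emph{2. Moving the centre of projection.} Let $j<J$ and $Q\in\DD_j$. Let $\xi,\xi_0$ lie in the same cell $P\subset U_0$ of level $l=l_j$. From now on $Q',Q''$ denote cubes of $\DD_{j+1}$ contained in $Q$. The map $\Delta=\pi_\xi-\pi_{\xi_0}$ is $C2^{-l}$-Lipschitz on $U'$. Put
\[ b_{Q'}=\Delta(\eta_{Q'})-\Delta(\eta_Q),\qquad u_{Q'}(\xi)=e^{-iR\langle\zeta,b_{Q'}\rangle}. \]
We claim that
\begin{equation}\label{eq.move}
\|F_Q^\xi\|_r\le\Big\|\sum_{Q'}u_{Q'}(\xi)F_{Q'}^{\xi_0}\Big\|_r+\frac CT\sum_{i\ge1}2^{-i}\GG_i(Q,\xi_0).
\end{equation}

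First consider a function $w$ on $Q$ with $|w|\le1$, which is $\Lambda L^{j+1}$-Lipschitz on each $Q'$, where $\Lambda\ge1$. Let $w_i$ be the function equal on each cube of $\DD_{j+i}$ to the value of $w$ at the centre. Then $w=w_1+\sum_{i\ge2}(w_i-w_{i-1})$ and $|w_i-w_{i-1}|\le C\Lambda L^{2-i}$. Since $L\ge4$, inequality \eqref{eq.holder} gives
\begin{equation}\label{eq.weights}
\sum_{Q'}\|\psi_m*\pi_{\xi_0}(w\,\mu|_{Q'})\|_r\le C\Lambda\sum_{i\ge1}2^{-i}\GG_i(Q,\xi_0).
\end{equation}

On $Q'$, let $E(\eta)=\Delta(\eta)-\Delta(\eta_{Q'})$. This map is bounded by $C/(TR)$ and is $CL^{j+1}/(TR)$-Lipschitz. Expanding the entire function $\psi_m$ in its Taylor series, we get
\begin{align*}
F_{Q'}^\xi(y+\Delta(\eta_Q))&=\int_{Q'}\psi_m\big(y-b_{Q'}-\pi_{\xi_0}\eta-E(\eta)\big)\,d\mu(\eta)\\
&=\sum_\alpha\frac{(-1)^{|\alpha|}}{\alpha!}\,\partial^\alpha\big[\psi_m*\pi_{\xi_0}(E^\alpha\mu|_{Q'})\big](y-b_{Q'}).
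\end{align*}
The series converges in $L^r$ by \eqref{eq.bernstein}. For $\alpha\ne0$, apply \eqref{eq.bernstein} and then \eqref{eq.weights}, with $w=(TR/C)^{|\alpha|}E^\alpha$ and $\Lambda=|\alpha|$. The norms of all these terms, summed over $Q'$ and $\alpha\neq0$, are bounded by the last term of \eqref{eq.move}.

The term $\alpha=0$ is $F_{Q'}^{\xi_0}(y-b_{Q'})$. As $|b_{Q'}|\le CL/(TR)$, it differs from $u_{Q'}(\xi)F_{Q'}^{\xi_0}$ by at most $CT^{-1}\|F_{Q'}^{\xi_0}\|_r$ in norm. Sum over $Q'$ using \eqref{eq.holder}. Since translation by $\Delta(\eta_Q)$ preserves the norm, \eqref{eq.move} follows.

\smallskip
\emph{3. Cancellation.} Let $f_l(\xi)$ be the number of levels $i\in[l,l+2k)$ at which $P_i(\xi)$ is not $c$-spread. Call $P\in\PP_l$ \emph{good} if $\int f_l\,d\kappa_P\le a/2$, and \emph{bad} otherwise. We keep the notation of step 2 and show that, if $P$ is good, then for every $\xi_0\in P$,
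\begin{multline}\label{eq.good}
\Big(\int\|F_Q^\xi\|_r^r\,d\kappa_P(\xi)\Big)^{1/r}\le(2H)^{1/r'}\GG_1(Q,\xi_0)\\+\frac CT\sum_{i\ge1}2^{-i}\GG_i(Q,\xi_0)+O(R^{-2})\,\mu(Q).
\end{multline}

For $y\in V$ let $I(y)$ be the set of cubes $Q'$ with $|y-\pi_{\xi_0}\eta_{Q'}|\le C_1L^{-j-1}$. We take $C_1$ so large that $Q'\notin I(y)$ implies that $y$ is at distance at least $L^{-j-1}\ge R^{\eps-1}$ from $\pi_{\xi_0}(Q')$. As $\psi$ decays rapidly, we may restrict the sum over $Q'$ in \eqref{eq.move} to $I(y)$ at each point $y$, at a cost $O(R^{-2})\mu(Q)$ in norm.

Let $Q',Q''\in I(y)$, and suppose that $\ell=|\eta_{Q'}-\eta_{Q''}|\ge TL^{-j-1}$. For a given $Q'$ this excludes at most $H$ cubes $Q''$. Up to a constant of modulus $1$, we have $u_{Q'}\bar u_{Q''}=e^{-it\vartheta}$, where
\[ t=R\ell,\qquad\vartheta(\xi)=\ell^{-1}\langle\zeta,\pi_\xi\eta_{Q'}-\pi_\xi\eta_{Q''}\rangle. \]
The $C^2$ norm of $\vartheta$, and its Lipschitz constant for $d_G$, are at most some $C_0\ge1$. Lemma \ref{lemma.transv} gives $|\nabla\vartheta(\xi_0)|\ge c_0-2C_1/T$. Hence $|\nabla\vartheta|\ge c_0/2$ on $P$, as $k$ and $m$ are large. Moreover $2^l\le t\le\sqrt D\,2^{l+k}/T$. So the integer $i$ defined by $2^{i-1}<C_0t\le2^i$ lies in $[l,l+k]$.

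Since $P$ is good, $f_l\le a$ on at least half of $P$. Each point where $f_l\le a$ lies in a $c$-spread cell of some level $i'\in[i,i+a]$. The maximal such cells are therefore disjoint subsets of $P$ which carry half of its mass. Let $P'$ be one of them, of level $i'$. The oscillation of $t\vartheta$ on $P'$ is at most $1$. By \eqref{eq.taylor}, for $m$ large, the standard deviation of $t\vartheta$ for $\kappa_{P'}$ is at least
\[ t\Big(\frac{c_0}{2}\sqrt c\,2^{-i'}-C4^{-i'}\Big)\ge\frac{c_0\sqrt c}{8C_0}\,2^{-a}. \]
Using $\cos x\le1-x^2/3$ for $|x|\le1$, we obtain
\[ \Big|\int e^{-it\vartheta}d\kappa_{P'}\Big|\le1-\tfrac13\operatorname{Var}_{\kappa_{P'}}(t\vartheta)\le1-2\beta, \]
because $k$ is large. Consequently $|\int u_{Q'}\bar u_{Q''}\,d\kappa_P|\le1-\beta$.

As $\#I(y)\le L^D$, lemma \ref{lemma.phases} applies for each $y$, with the coefficients $F_{Q'}^{\xi_0}(y)$, $Q'\in I(y)$. We raise its conclusion to the power $r$ and integrate in $y$. Together with \eqref{eq.move}, this proves \eqref{eq.good}.

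\smallskip
\emph{4. Iteration.} Let $n_j(\xi)$ be the number of indices $i$, $j\le i<J$, such that $P_{l_i}(\xi)$ is bad; thus $n_j=0$ for $j\ge J$. Put
\[ W_j=L^{-D(r-1)n_j},\qquad S_j=\Big(\int_{U_0}W_j(\xi)\sum_{Q\in\DD_j}\|F_Q^\xi\|_r^r\,d\kappa(\xi)\Big)^{1/r}. \]
We have $W_j\le W_{j+1}\le1$. Since $l_j$ decreases with $j$, the weight $W_j$ is constant on cells of level $l_j$. On a good cell we use \eqref{eq.good} and take the $L^r$ norm in $\xi_0$. On a bad cell we use $\|F_Q^\xi\|_r\le L^{D/r'}\GG_1(Q,\xi)$, and the factor $L^{D/r'}$ is absorbed because $W_j^{1/r}=L^{-D/r'}W_{j+1}^{1/r}$ there. Minkowski's inequality then gives, for $j<J$,
\[ S_j\le(2H)^{1/r'}S_{j+1}+\frac CT\sum_{i\ge1}2^{-i}S_{j+i}+O(R^{-2}). \]
Let $S_j^*=\sup_{i\ge j}S_i$. For $k$ large we have $C/T\le1/r'$, so $(2H)^{1/r'}+C/T\le2^{Ca/r'}$. Therefore
\[ S_j^*\le2^{Ca/r'}S_{j+1}^*+O(R^{-2})\qquad(j<J). \]
On the other hand $\|F_Q^\xi\|_r\lesssim R^{p/r'}\mu(Q)$, so the hypothesis on $\mu$ yields
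\[ S_J^*\lesssim R^{p/r'}L^{-Js/r'}\lesssim R^{(p-s+D\eps)/r'}. \]
Since $Ja\le\eps m$ and $s\le r'$, we conclude that $S_0\lesssim R^{(p-s+C\eps)/r'}$. By the Borel-Cantelli lemma, for $\kappa$-almost every $\xi\in U_0$ and all large $m$,
\begin{equation}\label{eq.weighted}
L^{-Dn_0(\xi)/r'}\,\|\psi_m*\pi_\xi\mu\|_r\le R^{(p-s+C\eps)/r'},
\end{equation}
with a larger $C$.

\smallskip
\emph{5. Counting bad cells.} By the definition of bad cells and by \eqref{eq.lln}, for almost every $\xi\in\Omega(\eps,c)$,
\[ n_0(\xi)\le\frac2a\sum_{j<J}\mathbf E(f_{l_j}|\PP_{l_j})(\xi)=\frac2a\sum_{j<J}f_{l_j}(\xi)+o(m)\le\frac{4\eps^2m}{a}+o(m), \]
because each level lies in at most two of the intervals $[l_j,l_j+2k)$. So $n_0(\xi)\le5\eps m/k$ for large $m$, that is, $L^{n_0(\xi)}\le R^{5\eps}$. We insert this in \eqref{eq.weighted}.
\end{proof}

\subsection{Proof of theorem \ref{th.proj}}
For each $s'<s$, the measure $\mu$ is a countable sum of measures giving mass $O(\rho^{s'})$ to spherical balls of radius $\rho$, and it has no atoms. The space $\partial^2X$ is covered by countably many sets $U\times U'$, and each $U$ is almost covered by the cells it contains. Both conclusions of the theorem pass to countable sums of measures. We may thus place ourselves in the setting of proposition \ref{prop.main}.

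Fix $\eps$. By lemma \ref{lemma.cells}, the sets $\Omega(\eps,1/i)$, $i\ge1$, almost cover $U_0$. Consider one of them, with the corresponding $k$ and $r$. Let $\chi$ be a smooth function equal to $1$ on the unit ball and supported in the ball of radius $2$. The function $\chi(\zeta)-\chi(2\zeta)$ is a finite sum of functions $\hat\psi$ as in the proposition. So for almost every $\xi$ in our set, the Littlewood-Paley pieces $\nu^{(m)}$ of $\nu=\pi_\xi\mu$ satisfy
\[ \|\nu^{(m)}\|_r\lesssim2^{m(p-s+C\eps)/r'}. \]
If $s>p$ and $\eps$ is small, these norms are summable, and $\nu$ has a density in $L^r$.

If $s\le p$, choose a Schwartz function $\Phi\ge0$ with $\Phi(0)>0$ and with spectrum in the unit ball, and put $\Phi_m(y)=2^{mp}\Phi(2^my)$. Summing the pieces up to $m$ gives $\|\Phi_m*\nu\|_r\lesssim2^{m(p-s+C\eps)/r'}$. By positivity,
\[ \sum_Q\nu(Q)^r\lesssim2^{-m(s-C\eps)(r-1)}, \]
the sum being over the dyadic cubes of side $2^{-m}$ in $V$. The cubes with $\nu(Q)\ge2^{-m(s-(C+1)\eps)}$ thus have total mass $O(2^{-m\eps(r-1)})$. By the Borel-Cantelli lemma, $\dim_*\nu\ge s-(C+1)\eps$. It remains to let $\eps\to0$. \qed

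\section{Dimension of conditional measures}

\subsection{The Ledrappier-Young formula}
Let $\Gamma$ be a discrete subgroup of $G$, and let $\lambda$ be a probability measure on $\Gamma\backslash G$ which is invariant and ergodic under $MA$. We denote by $\sigma_x$ its conditional measures along $N$ (see \cite{D1,EL}). They are Radon measures on $N$, defined up to a scalar, whose support contains $e$. Almost surely, $\sigma_{xa_t}$ is the image of $\sigma_x$ by $n\mapsto e^t\cdot n$, and they are equivariant under $M$ in the same way. For almost every $x$ and $\sigma_x$-almost every $n$, the point $xn$ lies in any prescribed conull set, and $\sigma_{xn}$ is the image of $\sigma_x$ under left translation by $n^{-1}$.

\begin{theorem}[{\cite[sections 3, 4 and theorem D]{D1}}]\label{th.LY}
There are numbers $h=\dim(\lambda,N)$, $d_Z=\dim(\lambda,Z)$ and $d_T=\DimT(\lambda,N/Z)$, with $h=d_Z+d_T$, such that for almost every $x$ and every open ball $B\subset N$ centred at $e$:
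\begin{enumerate}
\item $\sigma_x$ is exact-dimensional of dimension $h$ for the Heisenberg metric;
\item $\pr(\sigma_x|_B)$ has lower pointwise dimension $d_T$ almost everywhere;
\item almost all conditional measures of $\sigma_x|_B$ on the fibres of $\pr$ are exact-dimensional of dimension $d_Z$ for the Heisenberg metric.
\end{enumerate}
\end{theorem}

The theorem is stated in \cite{D1} for an action with uniformly discrete stabilizers and a measure ergodic under a single transformation; here is why it applies. If $xn=x$ with $n\in N\setminus\{e\}$, then $xa_{-t}$ is fixed by $e^{-t}\cdot n$, so it leaves every compact set as $t\to+\infty$. By recurrence, $N$ acts freely on an invariant conull set. Next, the $a_1$-ergodic components of $\lambda$ have the same conditional measures along $N$ and $Z$ as $\lambda$, by the Hopf argument \cite[section 7]{EL}. We apply \cite{D1} to each component. The resulting dimensions are $MA$-invariant functions of $x$, hence constant.

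On a fibre of $\pr$, the Euclidean metric is comparable to the square of the Heisenberg metric. The lower pointwise dimension of a measure on a Euclidean product is at least that of its projection plus that of its fibre measures \cite[Lemma 11.3.1]{LY}. So, as observed in \cite{D1},
\begin{equation}\label{eq.super}
\dim_*\sigma_x\ge d_T+\tfrac12d_Z\qquad\text{for the Euclidean metric.}
\end{equation}

\subsection{Product structure}
Let $\mu^-,\mu^+$ be probability measures on $\partial X$ such that $\mu^-\otimes\mu^+$ is carried by $\partial^2X=G/MA$. Together with the Haar measure of $MA$, they define a measure $\omega$ on $G$.

\begin{definition}
We call $(\lambda,\mu^-,\mu^+)$ a \emph{product triple} if $\lambda$ is as above and $\omega$ is absolutely continuous with respect to the lift of $\lambda$ to $G$.
\end{definition}

In the coordinates $g\mapsto(gN,g^+)$, the measure $\omega$ is equivalent to a product whose second factor is $\mu^+$. Absolute continuity passes to conditional measures on the fibres of $G\to G/N$. So for a product triple,
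\begin{equation}\label{eq.ac}
\mu^+\ll\phi_g\sigma_{\Gamma g}\qquad\text{for $\omega$-almost every }g.
\end{equation}

\begin{lemma}\label{lemma.diffuse}
Let $(\lambda,\mu^-,\mu^+)$ be a product triple. If the support of $\mu^-$ is Zariski-dense in $\partial X$, then $\mu^-$ is absolutely continuous with respect to a diffuse measure.
\end{lemma}

\begin{proof}
Right translation by an element of $K$ which exchanges $0$ and $\infty$ produces a product triple with $\mu^-$ and $\mu^+$ exchanged. We may therefore prove the statement for $\mu^+$.

Let $j(x,\rho)$ be the dimension of the linear span of $\pr(\supp\sigma_x\cap\{\|n\|<\rho\})$. It is non-decreasing in $\rho$. Its law does not depend on $\rho$, since $j(xa_t,e^t\rho)=j(x,\rho)$. Hence it is almost surely independent of $\rho$, and by ergodicity it is constant. By \eqref{eq.ac}, $\supp\sigma_x$ is Zariski-dense in $N$ for a set of $x$ of positive measure, so the constant is $p$. As $e\in\supp\sigma_x$, it follows that for $0<\tau<1$ the function
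\[ f_\tau(x)=\frac{1}{\sigma_x\{\|n\|\le1/\tau\}}\ \inf_{|w|=1,\ t\in\R}\int_{\|n\|\le\tau}\big(\langle w,\pr n\rangle-t\big)^2\,d\sigma_x(n) \]
is almost surely positive. By Birkhoff's theorem, for almost every $x$ and all rational $\tau$, the density of $\{l:\ f_\tau(xa_{l\log2})<c\}$ exists and tends to $0$ as $c\to0$ through rational values. For the other values of $l$,
\begin{equation}\label{eq.spread}
\inf_{|w|=1,\ t\in\R}\int_{\|n\|\le\tau2^{-l}}\big(\langle w,\pr n\rangle-t\big)^2d\sigma_x\ge c\,4^{-l}\sigma_x\{\|n\|\le2^{-l}/\tau\}.
\end{equation}

Take an $\omega$-typical $g_0$. Multiply $\sigma_{\Gamma g_0}$ by a positive continuous function to make it finite, and let $\kappa$ be its image under $\phi_{g_0}$. Then $\mu^+\ll\kappa$. For $\kappa$-almost every $\xi$, write $\xi=g^+$ with $g\in g_0N$. The point $x=\Gamma g$ has the property just proved, and near $\xi$ the measure $\kappa$ is comparable to $\phi_g\sigma_x$. The chart $\phi_g$ is locally bilipschitz and preserves horizontal directions, so
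\[ v_\xi(\phi_g(n))=A_g(\pr n)+O(\|n\|^2) \]
for some $A_g\in\mathrm{GL}(V)$. The error is $O(4^{-l})$ on the domain of integration in \eqref{eq.spread}, which is negligible compared with $\sqrt c\,2^{-l}$. Thus \eqref{eq.spread}, used with a smaller $\tau$, gives the inequality of definition \ref{def.diffuse} at $\xi$, with a smaller $c$.
\end{proof}

\subsection{Saturation of the transverse dimension}

\begin{theorem}\label{th.saturation}
Let $(\lambda,\mu^-,\mu^+)$ be a product triple such that $\supp\mu^-$ is Zariski-dense, and let $h=\dim(\lambda,N)$. Then
\[ d_T=\min\{h,p\},\qquad d_Z=\max\{0,h-p\}. \]
The measure $\mu^+$ is exact-dimensional, of dimension $h$ for the Gromov metric and $\Theta_p(h)$ for the spherical metric. If $h>p$, then $\pi_\xi\mu^+$ is absolutely continuous for $\mu^-$-almost every $\xi$.
\end{theorem}

\begin{proof}
By \eqref{eq.ac} and theorem \ref{th.LY}, $\mu^+$ has exact Gromov dimension $h$. By \eqref{eq.ac} and \eqref{eq.super}, it satisfies $\dim_*\mu^+\ge s:=d_T+d_Z/2$ for the spherical metric. Again by \eqref{eq.ac} and theorem \ref{th.LY}, for $\mu^-$-almost every $\xi$ the measure $\pi_\xi\mu^+$ is carried by a set of Hausdorff dimension at most $d_T$. Lemma \ref{lemma.diffuse} and theorem \ref{th.proj} now give
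\[ d_T\ge\min\{d_T+\tfrac12d_Z,\ p\} \]
(this is trivial if $s=0$). Since $d_T\le p$, either $d_Z=0$ or $d_T=p$. Together with $h=d_Z+d_T$, this determines $d_T$ and $d_Z$, and shows that $s=\Theta_p(h)$.

The measure $\mu^+$ is carried by a set of Gromov packing dimension at most $h$. By \eqref{eq.upper}, its upper pointwise spherical dimension is at most $\Theta_p(h)$ almost everywhere, which proves exactness. Finally, $h>p$ implies $s>p$, and theorem \ref{th.proj} gives absolute continuity.
\end{proof}

\section{Hausdorff dimension of limit sets}

We will use the following remark. If $S$ generates a Zariski-dense subgroup of $G$, then any non-empty subset of $\partial X$ which is mapped into itself by each element of $S$ is Zariski-dense. Indeed its Zariski closure is preserved by $S$, by the descending chain condition, and hence by $G$.

\subsection{Groups with finite BMS measure}

\begin{theorem}\label{th.bms}
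Let $\Gamma\subset G$ be discrete and Zariski-dense, with finite BMS measure $\lambda$ and Patterson-Sullivan measure $\mu$, both normalized. The conclusions of theorem \ref{th.saturation} hold with $\mu^\pm=\mu$ and $h=\delta_\Gamma$. The conclusion of theorem C holds as well.
\end{theorem}

\begin{proof}
The measure $\mu$ has no atoms, its support is $\Lambda_\Gamma$, and the BMS measure is ergodic under the geodesic flow \cite{Roblin}. Its $M$-invariant lift $\lambda$ to $\Gamma\backslash G$ is thus $MA$-ergodic, and $(\lambda,\mu,\mu)$ is a product triple by construction. The set $\Lambda_\Gamma$ is Zariski-dense by the remark above.

The conditional measures of $\lambda$ are the horospherical Patterson-Sullivan measures. In their usual normalization they satisfy
\[ \sigma_x\{\|n\|\le e^{-t}\}=e^{-\delta_\Gamma t}\sigma_{xa_t}\{\|n\|\le1\}, \]
so recurrence gives $h=\delta_\Gamma$.

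For theorem C, apply lemma \ref{lemma.diffuse} and theorem \ref{th.proj} to Frostman measures on $\mathcal E$. The upper bound on the dimension holds because $\pi_\xi$ is smooth.
\end{proof}

\subsection{Schottky semigroups}
For a general group we replace the BMS measure by a measure coming from a semigroup. The construction follows Bishop and Jones \cite{BJ}; Zariski-dense semigroups of large exponent are also constructed in \cite{Skenderi}.

\begin{proposition}\label{prop.semigroup}
Let $\Gamma\subset G$ be discrete and Zariski-dense, and let $0<\eps<\delta_\Gamma/3$. There is a product triple $(\lambda,\mu^-,\mu^+)$ such that $\supp\mu^-$ is Zariski-dense, $\mu^+$ is carried by $\Lambda_\Gamma^c$, and $\dim_*\mu^+\ge\delta_\Gamma-3\eps$ for the Gromov metric.
\end{proposition}

\begin{proof}
All distances on the boundary are Gromov distances. Let $|\gamma|=d(o,\gamma o)$, and for $|\gamma|>0$ let $\xi_\gamma^\pm$ be the endpoint of the ray from $o$ through $\gamma^{\pm1}o$. We have $d_G(\gamma\xi,\gamma\eta)\ge e^{-|\gamma|}d_G(\xi,\eta)$. By the Cartan decomposition, for each $\rho>0$ there is $C$ such that, outside $B(\xi_\gamma^-,\rho)$, the map $\gamma$ is $Ce^{-|\gamma|}$-Lipschitz with values in $B(\xi_\gamma^+,Ce^{-|\gamma|})$.

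\smallskip
\emph{1. Many generators.} By compactness there is a pair $(\zeta^-,\zeta^+)$ such that, for each of its neighbourhoods, the elements $\gamma$ with $(\xi_\gamma^-,\xi_\gamma^+)$ in that neighbourhood have growth exponent $\delta_\Gamma$. Multiplication on the left by a fixed $\gamma_0\in\Gamma$ replaces the pair by $(\zeta^-,\gamma_0\zeta^+)$. So we may assume that $\zeta^-\ne\zeta^+$.

Let $U^\pm$ be disjoint closed balls centred at $\zeta^\pm$. Say that $\gamma\in\Gamma$ is \emph{admissible} if, for both signs, $\gamma^{\pm1}$ maps $U^\pm$ into its interior and is $\frac12$-Lipschitz there. This is the case when $|\gamma|$ is large and $(\xi_\gamma^-,\xi_\gamma^+)$ is close to $(\zeta^-,\zeta^+)$.

For arbitrarily large $R$, there are at least $e^{(\delta_\Gamma-\eps)R}$ such elements with $R-1<|\gamma|\le R$. If two of them satisfy $\gamma U^+\cap\gamma'U^+\ne\emptyset$, then $d_G(\xi_\gamma^+,\xi_{\gamma'}^+)\le Ce^{-R}$, so $d(\gamma o,\gamma'o)$ is bounded independently of $R$. By discreteness, for a large $R$ we can extract a set $S_0$ with $\#S_0\ge e^{(\delta_\Gamma-2\eps)R}$ such that the sets $\gamma U^+$, $\gamma\in S_0$, are pairwise disjoint.

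\smallskip
\emph{2. Zariski density.} An admissible element $\gamma$ is loxodromic, with fixed points $\gamma_\pm$ in the interior of $U^\pm$. If $f\in\Gamma$ and $f\gamma_+\ne\gamma_-$, then $\gamma^jf\gamma^j$ is admissible for large $j$. The condition on $f$ is Zariski-open, so the admissible elements generate a Zariski-dense group.

Choose a finite set $S_1\ni\gamma$ of admissible elements for which the Zariski closure of $\langle S_1\rangle$ has maximal dimension. Its Lie algebra is non-zero and is normalized by all admissible elements. As $\mathfrak g$ is simple, $\langle S_1\rangle$ is Zariski-dense.

\smallskip
\emph{3. The measures $\mu^\pm$.} Let $S$ be the disjoint union of $S_0$ and $S_1$. For a small $t>0$, give total weight $1-t$ to $S_0$ and $t$ to $S_1$, uniformly in each. Let $\mathbf P$ be the Bernoulli measure on $S^{\mathbf Z}$. Define $\xi^\pm(s)$ by
\[ \{\xi^+(s)\}=\bigcap_{j\ge1}s_1\cdots s_jU^+,\qquad\{\xi^-(s)\}=\bigcap_{j\ge0}s_0^{-1}\cdots s_{-j}^{-1}U^-. \]
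These two points are independent; let $\mu^\pm$ be their laws. The support of $\mu^-$ is mapped into itself by $S^{-1}$, so it is Zariski-dense. The element $(s_1\cdots s_j)^{-1}$ sends $(\xi^-(s),\xi^+(s))$ into the compact subset $U^-\times U^+$ of $\partial^2X$. Hence the points $s_1\cdots s_jo$ tend to $\xi^+(s)$ within bounded distance of a geodesic, and $\xi^+(s)\in\Lambda_\Gamma^c$.

Condition on the positions and values of the letters from $S_1$. Let $j_1$ be their number among $s_1,\dots,s_j$, so that $j_1/j\to t$ almost surely. Let $\rho$ be the least distance between two of the sets $\gamma U^+$, $\gamma\in S_0$, and let $R_1=\max_{S_1}|\gamma|$. Two sequences with the same conditioning which differ at some place in $[1,j]$ give points $\xi^+$ at distance at least $\rho e^{-jR-j_1R_1}$. A set of smaller diameter thus has conditional measure at most $(\#S_0)^{-(j-j_1)}$. So almost every conditional measure, and therefore $\mu^+$, vanishes on sets of dimension less than
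\[ \frac{(1-t)\log\#S_0}{R+tR_1}. \]
This number exceeds $\delta_\Gamma-3\eps$ when $t$ is small.

\smallskip
\emph{4. The measure $\lambda$.} Let $\Sigma$ be the set of pairs $(s,g)$ with $g^\pm=\xi^\pm(s)$. It is a principal $MA$-bundle over $S^{\mathbf Z}$. We give it the measure built from $\mathbf P$ and the Haar measure, whose image in $G$ is $\omega$. The map $(s,g)\mapsto((s_{i+1})_i,s_1^{-1}g)$ preserves this measure and commutes with $MA$. It decreases the Busemann function $b_{g^+}(o,go)$ by $b_{\xi^+(s)}(o,s_1o)$. This quantity is minus the logarithm of the conformal derivative of $s_1$ at an interior point of $U^+$, so it lies in $[\log2,|s_1|]$.

The quotient of $\Sigma$ by this map is thus a principal $M$-bundle over a suspension of the Bernoulli shift. It has finite measure and is $MA$-ergodic. Let $\lambda$ be the normalized image of its measure under $(s,g)\mapsto\Gamma g$. A $\lambda$-null set has null preimage in the quotient, hence in $\Sigma$. So $(\lambda,\mu^-,\mu^+)$ is a product triple.
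\end{proof}

\subsection{The dimension formula}\label{s.formula}
We now allow $X$ to be any of the spaces considered in the introduction.

\begin{theorem}\label{th.sets}
Let $\Gamma$ be a non-elementary discrete group of isometries of $X$, and let $Y$ be the smallest complete totally geodesic submanifold with $\Lambda_\Gamma\subset\partial Y$. Then $\dim_E(\Lambda_\Gamma^c)=\Theta_{p(Y)}(\delta_\Gamma)$.
\end{theorem}

\begin{proof}
We first recall the standard reduction to the Zariski-dense case. Passing to a subgroup of finite index changes neither the limit sets nor the exponent. So we may assume that $\Gamma$ lies in the identity component $H$ of its Zariski closure. The group $H$ fixes no boundary point, whereas a non-trivial unipotent subgroup fixes exactly one. Hence $H$ is reductive, and by Mostow's theorem \cite{Mostow} it is stable under a Cartan involution. It therefore has a totally geodesic orbit $Y'$, on which it acts with compact kernel through the whole connected isometry group.

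Since $\Lambda_\Gamma\subset\partial Y'$ is infinite, $Y'$ is a rank one symmetric space of dimension at least $2$. The image of $\Gamma$ in its connected isometry group is discrete and Zariski-dense. Thus $\Lambda_\Gamma$ is Zariski-dense in $\partial Y'$, and $Y'=Y$. If we take $o\in Y$, the spherical and Gromov metrics of $\partial X$ restrict to those of $\partial Y$.

We know that $\dim_G(\Lambda_\Gamma^c)=\delta_\Gamma$ \cite{BJ,Paulin}. Suppose that $Y$ has constant curvature. If it is $-1$, then $d_G\asymp d_E$ on $\partial Y$ and $\delta_\Gamma\le p(Y)$. If it is $-4$, then $d_G^2\asymp d_E$ on $\partial Y$ and $p(Y)=0$. The formula holds in both cases.

Otherwise the preceding sections apply to $Y$, with $p=p(Y)$. The upper bound is \eqref{eq.upper}. For the lower bound, take the triple given by proposition \ref{prop.semigroup}. By theorem \ref{th.saturation} we have $h\ge\delta_\Gamma-3\eps$, and $\mu^+$ has spherical dimension $\Theta_p(h)$. As $\mu^+$ is carried by $\Lambda_\Gamma^c$, we get $\dim_E(\Lambda_\Gamma^c)\ge\Theta_p(\delta_\Gamma-3\eps)$ for every small $\eps$.
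\end{proof}

\subsection{Examples}
The following is an instance of the exponent gap argument of Dal'bo, Otal and Peign\'e \cite{DOP}.

\begin{proposition}\label{prop.examples}
For each $n\ge2$ there is a Zariski-dense convex cocompact subgroup $\Gamma$ of $\PU(1,n)$, with $\Lambda_\Gamma\ne\partial\Hc^n$ and $\delta_\Gamma>2n-2$. For $n=2$ there is such a Schottky group.
\end{proposition}

\begin{proof}
We use the ball model. The projection $\varpi$ of the unit sphere of $\mathbf C^n$ onto the closed unit ball of $\mathbf C^{n-1}$ is equivariant under $\mathbf{SU}(1,n-1)$. Let $\Gamma_0$ be a torsion-free cocompact lattice in this group, and let $O$ be a small ball in $\Hc^{n-1}$ whose $\Gamma_0$-translates have disjoint closures. Choose disjoint compact sets $O^\pm\subset\varpi^{-1}(O)$ and a loxodromic element $g$ such that $g^{\pm1}(\partial\Hc^n\setminus O^\mp)\subset O^\pm$. By Klein's combination theorem, $\Gamma=\langle\Gamma_0,g\rangle$ is the free product $\Gamma_0*\langle g\rangle$, it is convex cocompact, and its domain of discontinuity is not empty.

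The words $g\gamma_1g\gamma_2\cdots g\gamma_j$ with $\gamma_i\in\Gamma_0$ are pairwise distinct, so
\begin{equation}\label{eq.poincare}
\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\ge\sum_{j\ge1}\Big(e^{-s|g|}\sum_{\gamma\in\Gamma_0}e^{-s|\gamma|}\Big)^j.
\end{equation}
The Poincar\'e series of $\Gamma_0$ diverges at $2n-2$. The right side is therefore infinite for some $s>2n-2$, and $\delta_\Gamma>2n-2$. Proper totally geodesic submanifolds have volume growth exponent at most $2n-2$, so $\Gamma$ is Zariski-dense by the proof of theorem \ref{th.sets}.

For $n=2$, take instead for $\Gamma_0$ a free lattice of $\mathbf{SU}(1,1)$ whose two generators pair the sides of an ideal quadrilateral containing $\overline O$. Move the four sides slightly apart. This gives Schottky groups $\Gamma_t$, $t>0$, whose generators tend to those of $\Gamma_0$ as $t\to0$. For small $t$ the group $\langle\Gamma_t,g\rangle$ is a Schottky group of rank three, with ping-pong sets $O^\pm$ and the preimages under $\varpi$ of four half-planes. By Fatou's lemma, $\sum_{\gamma\in\Gamma_t}e^{-s|\gamma|}\to\infty$ as $t\to0$ and $s\to2$. We conclude from \eqref{eq.poincare} as before.
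\end{proof}

\subsection{Discussion}
Let us go through the questions of \cite{D1}. Theorem A answers question 1. Theorems A and B give positive answers to questions 3 and 5 and prove the formula $(*)$ stated there. Theorem B also confirms the absolute continuity of the transverse measure, which is mentioned there as a possibility. The groups of proposition \ref{prop.examples} have $\dim(\lambda,Z)>0$, which answers question 4.

Question 2 asks whether a Zariski-dense Schottky subgroup of $\PU(1,n)$ must satisfy $\delta_\Gamma\le2n-2$, $\dim_E\Lambda_\Gamma=\delta_\Gamma$ and $\dim(\lambda,Z)=0$. By theorems A and B these three properties are equivalent, and for $n=2$ they can fail. We have not settled the other dimensions.

\begin{question}
For $n\ge3$, is there a Schottky subgroup of $\PU(1,n)$ with $\delta_\Gamma>2n-2$?
\end{question}

In the complex case, it is shown in \cite[section 4.1]{D2} that, under the hypotheses of theorem B, the dimension of $\pi_\xi\mu$ is at least the transverse dimension for \emph{every} $\xi$. Combined with theorem B, this shows that $\pi_\xi\mu$ has dimension $\min\{\delta_\Gamma,2n-2\}$ for every $\xi$. Our proof of absolute continuity, on the other hand, needs an average over $\xi$.

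\begin{question}
If $\Gamma$ is Zariski-dense and convex cocompact with $\delta_\Gamma>p$, is $\pi_\xi\mu$ absolutely continuous for every $\xi$?
\end{question}

\end{document}
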